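\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\h}{{\rm h}}
\newcommand{\vv}{{\rm v}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\LVLH}{L^\infty_{\rm v}(L^2_{\rm h})}
\newcommand{\eqdefa}{\overset{\rm def}{=}}
\newcommand{\andf}{\quad\hbox{and}\quad}
\newcommand{\with}{\quad\hbox{with}\quad}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{col}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]

\begin{document}

\title[Global solutions with a locally slow variable]
{Global solutions of 3-D Navier-Stokes system with a locally slow variable}
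\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By an induction on scales, we prove that the 3-D Navier-Stokes system has a global smooth solution when the initial data has size $M\geq1$ in the critical Morrey space and, near each point and at each scale, has a derivative of size at most $e^{-CM^2}$ in one direction. The direction may depend on the point and on the scale. In particular, it suffices that $\|\p_3u_0\|_{\dot B^{-2}_{\infty,\infty}}\leq\exp(-C-C\|u_0\|^2_{\LVLH})$. As applications, we treat slowly varying data whose profile is merely in $C_0(\R;L^2(\R^2))$, and large data carried by thin knotted tubes. Compared with \cite{CZ,LZ,LPZ}, the auxiliary regularity assumptions are removed and a single exponential replaces the iterated ones.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with global regularity for the incompressible Navier-Stokes system
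\[
{\rm (NS3D)}\qquad\left\{\begin{array}{l}
\p_tu+\dive(u\otimes u)-\Delta u=-\nabla p,\qquad (t,x)\in\R^+\times\R^3,\\
\dive u=0,\\
u|_{t=0}=u_0,
\end{array}\right.
\]
when $u_0$ is large but depends slowly on one variable. With $x=(x_\h,x_3)$ in $\R^2_\h\times\R_\vv$, the model example is
\begin{equation}\label{slow}
u_{0,\e}(x)=(v_0^\h+\e w_0^\h,w_0^3)(x_\h,\e x_3)\with \dive_\h v_0^\h=0,\quad\dive w_0=0.
\end{equation}
We call $z$ the vertical variable of the profiles $v_0^\h$ and $w_0$, and we set
\[
\|f\|_{\dot B^{-s}_{\infty,\infty}}\eqdefa\sup_{t>0}t^{\frac s2}\|e^{t\Delta}f\|_{L^\infty}.
\]
For smooth decaying profiles and small $\e$, Chemin and Gallagher proved in \cite{CG} that $u_{0,\e}$ generates a global smooth solution. These data can be arbitrarily large in $\dot B^{-1}_{\infty,\infty}$, so they escape the theorem of Koch and Tataru \cite{KT}. Chemin and Zhang weakened the assumptions as follows.

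\begin{thm}[\cite{CZ}, Theorem 1.3]\label{thmCZ}
Take $w_0=0$ and $\sigma\in\,]0,1[$. Suppose that $v_0^\h$ lies in $H^1(\R^3)\cap L^\infty_\vv(\dot H^{-\sigma}_\h\cap H^1_\h)$, and that $v_0^\h$ and $\p_zv_0^\h$ lie in $L^2_\vv(\dot H^{-\frac12}_\h\cap\dot H^{\frac12}_\h)$. If $\e$ is small in terms of these norms, the solution with data \eqref{slow} is global and lies in $C_b(\R^+;\dot H^{\frac12})\cap L^2(\R^+;\dot H^{\frac32})$.
\end{thm}

Their proof approximates $u$ on the whole space by means of the solution of
\[
{\rm (NS2.5D)}\qquad \p_tu^\h+u^\h\cdot\nabla_\h u^\h-(\Delta_\h+\e^2\p_z^2)u^\h=-\nabla_\h p^\h,\quad\dive_\h u^\h=0,
\]
and rests on a bound, uniform in $\e$, for
\begin{equation}\label{diss}
\int_0^\infty\|\nabla_\h u^\h(t)\|^2_{\LVLH}\,dt.
\end{equation}
Liu and Zhang \cite{LZ} used this bound to treat general data with $\p_3u_0$ small in $L^2_\vv(\dot H^{-\frac12}_\h)$, under additional assumptions like those of Theorem \ref{thmCZ}. Liu, Paicu and Zhang \cite{LPZ} assumed instead that $u_0$ lies in the anisotropic Besov space $\mathcal B^{0,\frac12}$, a subspace of $\LVLH$, and that $|D_\h|^{-1}\p_3u_0$ is small in this space. In both papers, the smallness has to compensate at least three nested exponentials of norms of the data. See also \cite{Mi} for a condition on the horizontal vorticity.

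The two dimensional theory suggests that the energy of the slices, that is the norm of $\LVLH$, should be the only relevant size. But this norm does not control \eqref{diss}, because different slices may dissipate at very different times. We therefore give up the use of one approximate solution on the whole space. The argument becomes local, and its natural setting is the critical Morrey space $\cM$, defined by
\[
\|f\|_{\cM}^2\eqdefa\sup_{x\in\R^3,\,r>0}\frac1r\int_{B(x,r)}|f|^2dy .
\]
This space contains $\dot H^{\frac12}$ and $L^3$, and $\|f\|_\cM\leq\sqrt2\,\|f\|_{\LVLH}$. Large data in $\cM$ are known to generate global weak solutions (see \cite{LR,BT}).

\begin{defi}\label{defplanar}
Let $\eta>0$. A vector field $u_0$ in $\cM$ is \emph{$\eta$-planar} if, for every $x$ in $\R^3$ and every $r>0$, there is a unit vector $e=e(x,r)$ such that
\[
r^2\,\bigl|e\cdot\nabla e^{r^2\Delta}u_0\bigr|\leq\eta\quad\hbox{on the ball}\quad B(x,r/\eta).
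\]
\end{defi}

By a solution on $]0,T[$ we mean a function $u$ such that $\|u(t)\|_\cM+\sqrt t\,\|u(t)\|_{L^\infty}$ is bounded on $]0,T']$ for all $T'<T$, and
\begin{equation}\label{duhamel}
u(t)=e^{t\Delta}u_0-\int_0^te^{(t-s)\Delta}\PP\dive(u\otimes u)(s)\,ds,
\end{equation}
where $\PP$ is the Leray projector. Our main result is the following.

\begin{thm}\label{main}
There is a universal constant $C$ with the following property. Let $M\geq1$, and let $u_0$ be a divergence free vector field which satisfies $\|u_0\|_\cM\leq M$ and is $e^{-CM^2}$-planar. Then {\rm (NS3D)} has a global solution $u$, smooth for $t>0$, and
\begin{equation}\label{bound}
\|u(t)\|_\cM+\sqrt t\,\|u(t)\|_{L^\infty}\leq CM\quad\hbox{for all }t>0.
\end{equation}
If $\sqrt t\,\|e^{t\Delta}u_0\|_{L^\infty}$ tends to $0$ with $t$, then so does $\sqrt t\,\|u(t)\|_{L^\infty}$, and $u$ is the only solution with this property. If $u_0$ is in $\dot H^{\frac12}$, then $u$ is the Fujita-Kato solution and belongs to $C_b(\R^+;\dot H^{\frac12})\cap L^2(\R^+;\dot H^{\frac32})$.
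\end{thm}

Taking $e=e_3$ at all points and scales, we see that the theorem applies as soon as
\begin{equation}\label{uni}
\|\p_3u_0\|_{\dot B^{-2}_{\infty,\infty}}\exp\bigl(C(1+\|u_0\|_\cM^2)\bigr)\leq1.
\end{equation}

\begin{rmk}
The space $\dot B^{-2}_{\infty,\infty}$ is the largest critical space for $\p_3u_0$, and
\begin{equation}\label{embed}
\|f\|_{\dot B^{-2}_{\infty,\infty}}\leq C\min\bigl(\|f\|_{L^2_\vv(\dot H^{-\frac12}_\h)},\ \||D_\h|^{-1}f\|_{\LVLH}\bigr).
\end{equation}
Moreover $\|u_0\|^2_{\LVLH}\leq2\|u_0\|_{L^2}\|\p_3u_0\|_{L^2}$. Hence, up to the values of the constants, \eqref{uni} follows from the condition of \cite{LZ}, and from that of \cite{LPZ} when all the components are measured in $\mathcal B^{0,\frac12}$. The exponential in \eqref{uni} is the same as in the classical stability theorem for a single two dimensional flow on the torus \cite{If}.
\end{rmk}

\begin{rmk}
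We do not know whether the exponent $M^2$ is optimal, and we do not claim uniqueness for general data in $\cM$. The paper \cite{LPZ} also treats vanishing vertical viscosity, and allows $u_0^3$ to be measured in a norm of negative regularity. These two features are not covered here. Neither are the ill prepared analytic data of \cite{CGP}, nor the rough vertical velocities of \cite{Fu}.
\end{rmk}

Here is the plan of the proof. In the second section, we attach to each point $(t,x)$ an exactly two dimensional flow of energy at most $M^2$, whose data is weakly close to $u_0$ near $x$ at the scale $\sqrt t$. In the third section, we estimate the adjoint of the system linearized around such flows in a weighted $\dot H^1$ norm, at the cost $e^{CM^2}$. As this norm carries one derivative, the solution at time $t$ hardly feels what happened at much smaller times. In the fourth section, we prove by induction that $u$ stays close to the attached flows. The error at each step is superlinear in the previous ones, so the losses $e^{CM^2}$ do not accumulate.

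Several ingredients are borrowed. The use of Ladyzhenskaya's inequality plane by plane comes from the stability theory of two dimensional flows \cite{Ga,If}; see \cite{DL} for perturbations in weighted $L^2$ spaces. Energy estimates with Muckenhoupt weights are used in \cite{FL}, localization at the scale $\sqrt t$ in \cite{JS}, and weak closeness after rescaling in \cite{BCG}.

The fifth section contains two applications. In the first one, $C_0$ denotes continuous functions tending to $0$ at infinity.

\begin{thm}\label{thmslow}
Let $v_0^\h$ and $w_0$ belong to $C_0(\R_\vv;L^2(\R^2_\h))$. For $\e$ small enough, Theorem \ref{main} applies to the data \eqref{slow}, including its uniqueness statement. If $\p_z(v_0^\h,w_0)$ is in $L^2_\vv(\dot H^{-\frac12}_\h)$, it suffices that $\e\leq1$ and
\begin{equation}\label{explicit}
\e\,\|\p_z(v_0^\h,w_0)\|^2_{L^2_\vv(\dot H^{-\frac12}_\h)}\exp\bigl(C(1+\|(v_0^\h,w_0)\|^2_{\LVLH})\bigr)\leq1 .
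\end{equation}
\end{thm}

Since $H^1(\R^3)$ is contained in $C_0(\R_\vv;L^2_\h)$, the single assumption $v_0^\h\in H^1(\R^3)$ now gives the global solution of Theorem \ref{thmCZ}. Condition \eqref{explicit} allows both profiles to be multiplied by $c|\log\e|^{\frac12}$. In the corresponding example of \cite{LPZ}, $v_0^\h$ is fixed and $w_0$ is multiplied by $|\log\e|^\theta$ with $\theta<\frac14$.

The second application uses the freedom in the direction. Let $\gamma$ be a smooth embedded closed curve, parametrized by arclength, with a smooth direct orthonormal frame $(n_1,n_2,n_3)$ such that $n_3=\gamma'$. Let $\Psi$ be in $C_c^\infty(\R^2;\R^3)$. For small $\e$, define $\Psi_\e$ to be zero away from the curve and, near the curve, by
\[
\Psi_\e\bigl(\gamma(s)+y_1n_1(s)+y_2n_2(s)\bigr)\eqdefa\sum_{j=1}^3\Psi^j(y/\e)\,n_j(s).
\]

\begin{thm}\label{thmtube}
There is $c>0$, depending on the framed curve and on $\Psi$, such that for $\e\leq c$ and $0<\lambda\leq c|\log\e|^{\frac12}$, the data $u_0=\lambda\curl\Psi_\e$ generates a unique global smooth solution. If $\curl\Psi\neq0$, then $\|e\cdot\nabla u_0\|_{\dot B^{-2}_{\infty,\infty}}\geq c\lambda$ for every unit vector $e$.
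\end{thm}

The last section is independent of the others. It improves the estimate of \eqref{diss} given in \cite[Theorem 1.2]{CZ}, which reads $C_\sigma m^2(1+Q)\exp(C_\sigma m^2(1+m^2))$ in the notation below.

\begin{thm}\label{thm25}
Let $u_0^\h\neq0$ and $\nabla_\h u_0^\h$ be in $L^2(\R^3)\cap\LVLH$, with $\dive_\h u_0^\h=0$ and $u_0^\h$ in $L^\infty_\vv(\dot H^{-\sigma}_\h)$ for some $\sigma\in\,]0,1[$. Define $m$, $T$ and $Q$ by
\[
m=\|u_0^\h\|_{\LVLH},\quad mT^{\frac\sigma2}=\sup_{t>0}t^{\frac\sigma2}\|e^{t\Delta_\h}u_0^\h\|_{\LVLH},\quad m^2Q=T\|\nabla_\h u_0^\h\|^2_{\LVLH}.
\]
Then, for the solution of {\rm (NS2.5D)}, the integral \eqref{diss} is at most $Cm^2(\sigma^{-1}+m+\log_+Q)$.
\end{thm}

\section{Bounded solutions and planar flows}

We fix $M\geq1$. The letter $C$ denotes a universal constant and $K$ a constant of the form $e^{CM^2}$. Both may change from line to line. We set $\w x=(1+|x|^2)^{\frac12}$ and $L^2_\pm=L^2(\w x^{\pm2}dx)$. The norm of $\cM$ and Definition \ref{defplanar} are invariant under rigid motions and under the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$.

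Summing over dyadic annuli gives, for $L\geq0$,
\begin{equation}\label{morrey}
\|\w x^{-1}f\|_{L^2(|x|\geq L)}\leq\frac{C\|f\|_\cM}{(1+L)^{\frac12}}\andf
\|\nabla^ke^{t\Delta}f\|_{L^\infty}\leq\frac{C_k\|f\|_\cM}{t^{\frac{k+1}2}}\,\cdotp
\end{equation}
The kernel of $e^{t\Delta}\PP\dive$ is bounded by $C(\sqrt t+|x|)^{-4}$. This operator therefore has norm at most $Ct^{-\frac12}$ on $L^\infty$ and on $\cM$, and at most $Ct^{-1}$ from $\cM$ to $L^\infty$. Taking the geometric mean, we get, for $F=f\otimes g$ or $F=g\otimes f$,
\begin{equation}\label{bilin}
\|e^{t\Delta}\PP\dive F\|_{L^\infty}\leq Ct^{-\frac34}\|f\|_{L^\infty}\|g\|_{L^\infty}^{\frac12}\|g\|_\cM^{\frac12}.
\end{equation}
The weights $\w x^{\pm2}$ belong to the Muckenhoupt class $A_2$. We shall use that the Riesz transforms $R_j$ are bounded on $L^2(W dx)$ for $W$ in $A_2$, with a norm controlled by the $A_2$ constant (see \cite[Chapter V]{St}). We shall also use that
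\begin{equation}\label{orth}
\int F\cdot\nabla q\,dx=0\quad\hbox{if }\dive F=0\hbox{ and }(F,\nabla q)\in L^2_\pm\times L^2_\mp .
\end{equation}
Indeed, let $\chi_n=\chi(\cdot/n)$ be a standard cut-off and $c_n$ the mean of $q$ on the annulus $\mathcal A_n=\{n\leq|x|\leq2n\}$. Then $\int\chi_nF\cdot\nabla q=-\int(q-c_n)F\cdot\nabla\chi_n$. By Poincar\'e's inequality this is at most $C\|F\|_{L^2(\mathcal A_n)}\|\nabla q\|_{L^2(\mathcal A_n)}$, which tends to $0$.

We call a divergence free field $u_0$ \emph{regular} if it belongs to $\cM\cap L^\infty$ together with all its derivatives. By the theory of bounded solutions (see \cite[Section 4]{KNSS}), \eqref{duhamel} then has a unique maximal solution on an interval $[0,T^\star[$, bounded on compact subintervals. Moreover, for some universal $c>0$,
\begin{align}
\|u(s)\|_{L^\infty}\leq B\ &\Longrightarrow\ T^\star>s+cB^{-2}\ \hbox{ and }\ |u|\leq2B\hbox{ on }[s,s+cB^{-2}],\label{local}\\
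|u|\leq B\hbox{ on }[t-B^{-2},t]\ &\Longrightarrow\ \|\p_t^l\nabla^ku(t)\|_{L^\infty}\leq C_{k,l}B^{k+2l+1}.\label{smooth}
\end{align}
Differentiating \eqref{duhamel} and using the bound $Ct^{-\frac12}$ above, we see that all the space derivatives of $u$ stay bounded in $\cM\cap L^\infty$ on compact subintervals of $[0,T^\star[$. Hence $p=\sum R_iR_j(u^iu^j)$, $\nabla p$ and $\p_tu$ stay bounded in $L^2_-$.

\begin{lem}\label{energy}
Let $u_0$ be regular with $\|u_0\|_\cM\leq M$. Assume that $T^\star>1$ and that $\sqrt t\,\|u(t)\|_{L^\infty}\leq B$ on $]0,1]$. Then, for $R\geq1$ and $t\leq1$,
\[
\int\w{x/R}^{-2}|u(t,x)|^2dx\leq CM^2R\,e^{CB/R}.
\]
\end{lem}

\begin{proof}
The weight $W=\w{x/R}^{-2}$ satisfies $R|\nabla W|+R^2|\Delta W|\leq CW$, and its $A_2$ constant does not depend on $R$. Thus $\|W^{\frac12}p\|_{L^2}\leq C\|u\|_{L^\infty}\|W^{\frac12}u\|_{L^2}$ and
\[
\frac d{dt}\int W|u|^2\leq\int|u|^2\Delta W+\int(|u|^2+2p)\,u\cdot\nabla W\leq C\Bigl(\frac1{R^2}+\frac B{R\sqrt t}\Bigr)\int W|u|^2.
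\]
As $\int W|u_0|^2\leq CM^2R$ by \eqref{morrey} and scaling, Gronwall's lemma gives the result.
\end{proof}

Let $e$ be a unit vector, and $v_0$ a divergence free field with three components such that $e\cdot\nabla v_0=0$. Assume that $v_0$, seen as a function on the plane $e^\perp$, is in all the spaces $H^k$. Then $v_0$ is regular and generates a global solution $v$ with $e\cdot\nabla v=0$. Indeed, if $e=e_3$, then $v^\h$ solves the two dimensional Navier-Stokes system, while $v^3$ and $\omega=\p_1v^2-\p_2v^1$ solve
\begin{equation}\label{scalar}
\p_t\theta+v^\h\cdot\nabla_\h\theta-\Delta_\h\theta=0.
\end{equation}
We call $v$ a \emph{planar flow}. We denote by $\cV_M$ the set of planar flows, of any direction $e$, such that $\|v_0\|_{L^2(e^\perp)}\leq M$. This set is invariant under rigid motions and scaling.

\begin{lem}\label{planar}
There is a universal constant $C_0\geq1$ such that every $v$ in $\cV_M$ satisfies
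\[
\|v(t)\|_\cM\leq\sqrt2M,\qquad\int_0^\infty\|\nabla v\|^2_{L^2(e^\perp)}dt\leq M^2\andf\sqrt t\,\|v(t)\|_{L^\infty}\leq C_0M.
\]
\end{lem}

\begin{proof}
The first two bounds come from the energy identity on $\R^2$. For the third one, take $e=e_3$. Solutions of \eqref{scalar} satisfy Nash's estimate $\|\theta(t)\|_{L^\infty}\leq C(t-s)^{-\frac12}\|\theta(s)\|_{L^2}$, with $C$ independent of the drift (see \cite{CL}). This gives the bound for $v^3$. As $\|\omega(t)\|_{L^2}$ is nonincreasing, we have $t\|\omega(t)\|_{L^2}^2\leq M^2$. Nash's estimate with $s=t/2$ then gives $\|\omega(t)\|_{L^\infty}\leq CM/t$. We conclude with the two dimensional inequality $\|v^\h\|^2_{L^\infty}\leq C\|v^\h\|_{L^2}\|\omega\|_{L^\infty}$.
\end{proof}

Let us now define the weak distance between data. Let $Y$ be the space of divergence free fields $\phi$ which belong to all the $H^k(\R^3)$ and satisfy
\[
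\|\phi\|_Y\eqdefa\|\w x^2\nabla\phi\|_{L^2}<\infty.
\]
Hardy's inequality gives $\|\phi\|_{L^2_+}\leq C\|\phi\|_Y$. For $f$ in $\cM$, $t>0$ and $x$ in $\R^3$, we set
\[
|f|_{t,x}\eqdefa\sup_{\phi\in Y,\ \|\phi\|_Y\leq1}\Bigl|\int\sqrt t\,f(x+\sqrt t\,y)\cdot\phi(y)\,dy\Bigr|.
\]
For $t\leq1$, the field $t^{-1}\phi((\cdot-x)/\sqrt t)$ has norm at most $2\w x^2t^{-\frac34}\|\phi\|_Y$ in $Y$. Hence
\begin{equation}\label{change}
|f|_{t,x}\leq2\w x^2t^{-\frac34}|f|_{1,0}\quad\hbox{for }t\leq1.
\end{equation}

\begin{lem}\label{approx}
Let $u_0$ be $\eta$-planar with $\eta\leq\frac14$ and $\|u_0\|_\cM\leq M$. For every $(t,x)$, there is $v$ in $\cV_M$ such that $|u_0-v_0|_{t,x}\leq CM\eta^{\frac16}$.
\end{lem}

\begin{proof}
We may assume that $(t,x)=(1,0)$. Set $\ell=\eta^{\frac16}$, $L=\eta^{-\frac13}$ and $U=e^{\ell^2\Delta}u_0$. Then $\|U\|_\cM\leq M$ and $2L\leq\ell/\eta$. After a rotation, Definition \ref{defplanar} gives $|\p_3U|\leq\eta\ell^{-2}$ on $B(0,2L)$. Choose a smooth function $\chi$ on $\R^2$ with values in $[0,1]$, equal to $1$ for $|x_\h|\leq L$ and to $0$ for $|x_\h|\geq\sqrt3L$. Define
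\[
V(x_\h)\eqdefa\frac{\chi(x_\h)}{2L}\int_{-L}^LU(x_\h,z)\,dz .
\]
Then
\[
\|V\|^2_{L^2(\R^2)}\leq\frac1{2L}\int_{B(0,2L)}|U|^2\leq M^2\andf|U-V|\leq2L\eta\ell^{-2}\ \hbox{ on }B(0,L).
\]
Let $v_0^3=V^3$, and let $v_0^\h$ be the two dimensional Leray projection of $V^\h$. Then $v_0$ generates an element of $\cV_M$, and $V-v_0$ is a gradient which lies in $\cM$. Let $\|\phi\|_Y\leq1$. By \eqref{orth},
\[
\int(u_0-v_0)\cdot\phi=\int u_0\cdot(\phi-e^{\ell^2\Delta}\phi)+\int(U-V)\cdot\phi .
\]
Writing $\phi(x)-\phi(x-y)$ as an integral of $\nabla\phi$, we get $\|\phi-e^{\ell^2\Delta}\phi\|_{L^2_+}\leq C\ell$. So the first term is at most $CM\ell$. We split the second integral at $|x|=L$ and use \eqref{morrey} outside the ball. It is at most $CL^{\frac32}\eta\ell^{-2}+CML^{-\frac12}$. Each of these three quantities is at most $CM\eta^{\frac16}$.
\end{proof}

\section{Weighted estimate for the adjoint linearized system}

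Let $a$ and $b$ be in $\cV_M$, possibly with different directions. We consider on $[0,1]$ the backward linear system
\begin{equation}\label{adj}
\p_t\phi+\Delta\phi+f=\nabla q,\quad\dive\phi=0\with f^i\eqdefa a^j\p_j\phi^i+b^j\p_i\phi^j,
\end{equation}
where repeated indices are summed and $\nabla q=(I-\PP)f$. The coefficients are bounded with all their derivatives. So, for $\phi(1)$ in $Y$, there is a unique solution which is continuous in time with values in all the $H^k$. The following lemma is the heart of the proof.

\begin{lem}\label{adjoint}
We have $\|\phi(t)\|_Y\leq K\|\phi(1)\|_Y$ for all $t$ in $[0,1]$. Moreover, $\w x^2\nabla^2\phi$ belongs to $L^2([0,1]\times\R^3)$.
\end{lem}

\begin{proof}
Set $s=1-t$ and $g_{ki}=\p_k\phi^i$, so that $\p_ig_{ki}=0$. We apply $\p_k$ to \eqref{adj} and write $b^j\p_ig_{kj}=\p_i(b^jg_{kj})-g_{kj}\p_ib^j$. This gives
\begin{gather*}
\p_sg_{ki}-\Delta g_{ki}-a\cdot\nabla g_{ki}=h_{ki}+\p_i\pi_k\with\\
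h_{ki}\eqdefa g_{ji}\p_ka^j+g_{ij}\p_kb^j-g_{kj}\p_ib^j\andf\pi_k\eqdefa b^jg_{kj}-\p_kq .
\end{gather*}
Let $W=\min(\w x^2,n)$ with $n\geq1$. Then $|\nabla W|\leq2W^{\frac12}\leq2W$. The $A_2$ constant of $W$ exceeds that of $\w x^2$ by at most $1$, as is seen from $W^{-1}\leq\w x^{-2}+n^{-1}$. Hence, uniformly in $n$,
\[
\|W^{\frac12}\pi\|_{L^2}\leq C(\|a\|_{L^\infty}+\|b\|_{L^\infty})\|Wg\|_{L^2}.
\]
Multiplying the equation by $W^2g_{ki}$ and integrating, we find
\begin{align*}
\frac12\frac d{ds}\|Wg\|_{L^2}^2+\|W\nabla g\|_{L^2}^2={}&-2\int W\p_jW\,\p_jg_{ki}\,g_{ki}-\int W(a\cdot\nabla W)|g|^2\\
&-2\int W\p_iW\,\pi_k\,g_{ki}+\int W^2h_{ki}\,g_{ki}.
\end{align*}
The first three terms on the right are bounded by
\[
\frac14\|W\nabla g\|_{L^2}^2+C(1+\|a\|_{L^\infty}+\|b\|_{L^\infty})\|Wg\|_{L^2}^2.
\]
The last one is at most $C\int(|\nabla a|+|\nabla b|)|Wg|^2$. Let $e_a$ and $e_b$ be the directions of $a$ and $b$. On each plane orthogonal to $e_a$, we use Ladyzhenskaya's inequality $\|G\|_{L^4}^2\leq C\|G\|_{L^2}\|\nabla G\|_{L^2}$. Integrating along $e_a$, we get
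\[
\int|\nabla a||Wg|^2\leq C\|\nabla a\|_{L^2(e_a^\perp)}\|Wg\|_{L^2}\bigl(\|W\nabla g\|_{L^2}+\|Wg\|_{L^2}\bigr).
\]
The same holds for $b$, with the planes orthogonal to $e_b$. Altogether,
\begin{gather*}
\frac d{ds}\|Wg\|_{L^2}^2+\|W\nabla g\|_{L^2}^2\leq C\Lambda\|Wg\|_{L^2}^2\with\\
\Lambda\eqdefa1+\|a\|_{L^\infty}+\|b\|_{L^\infty}+\|\nabla a\|^2_{L^2(e_a^\perp)}+\|\nabla b\|^2_{L^2(e_b^\perp)}.
\end{gather*}
By Lemma \ref{planar}, the integral of $\Lambda$ over $[0,1]$ is at most $CM^2$. We apply Gronwall's lemma and let $n$ tend to infinity.
\end{proof}

By duality, this yields a pointwise comparison between a solution and a planar flow. We set $C_1\eqdefa4(C_0+1)$.

\begin{lem}\label{compare}
Let $u_0$ be regular. Assume that $T^\star>1$ and that $\sqrt t\,\|u(t)\|_{L^\infty}\leq C_1M$ on $]0,1]$. Then, for all $v$ and $a$ in $\cV_M$,
\[
|(u-v)(1,0)|\leq K\Bigl(|u_0-v_0|_{1,0}+\int_0^1\bigl\|\w x^{-2}|u-a|\,|u-v|\bigr\|_{L^2}dt\Bigr)^{\frac23}.
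\]
\end{lem}

\begin{proof}
Let $X$ be the quantity in parentheses. The difference $w=u-v$ solves
\[
\p_tw-\Delta w+a\cdot\nabla w+w\cdot\nabla v+(u-a)\cdot\nabla w=-\nabla P .
\]
Let $\phi$ solve \eqref{adj} with $b=v$ and $\|\phi(1)\|_Y\leq1$. The function $w$, its space derivatives, $\p_tw$ and $\nabla P$ are bounded in $L^2_-$. By Lemma \ref{adjoint}, $\phi$, $\nabla\phi$, $\nabla^2\phi$, $\nabla q$ and $\p_t\phi$ belong to $L^2([0,1];L^2_+)$. We may thus differentiate $\int w\cdot\phi$ in time and integrate by parts. The two pressure terms vanish by \eqref{orth}, and we obtain
\[
\int w(1)\cdot\phi(1)\,dx=\int w(0)\cdot\phi(0)\,dx+\int_0^1\!\!\int w^i(u-a)^j\p_j\phi^i\,dx\,dt .
\]
Lemma \ref{adjoint} then gives $Z\eqdefa|w(1)|_{1,0}\leq KX$.

It remains to prove that $|w(1,0)|\leq CM^6Z^{\frac23}$. As $|w(1,0)|\leq CM$, we may assume that $Z\leq1$. Fix $\zeta$ in $C_c^\infty(\R^3)$ with integral $1$ and vanishing moments of orders $1$ to $4$. Set $\zeta_\rho=\rho^{-3}\zeta(\cdot/\rho)$ for $0<\rho\leq1$. By \eqref{smooth}, we have $\|\nabla^5w(1)\|_{L^\infty}\leq CM^6$, so Taylor's formula gives
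\[
\Bigl|w^i(1,0)-\int\zeta_\rho w^i(1)\,dx\Bigr|\leq CM^6\rho^5.
\]
The field $\PP(\zeta e_i)$ decays like $|x|^{-3}$ and its gradient like $|x|^{-4}$. By scaling, $\PP(\zeta_\rho e_i)$ belongs to $Y$ with norm at most $C\rho^{-\frac52}$. By \eqref{orth}, $\int\zeta_\rho w^i(1)=\int w(1)\cdot\PP(\zeta_\rho e_i)$. Therefore
\[
|w(1,0)|\leq CM^6\rho^5+C\rho^{-\frac52}Z .
\]
We choose $\rho=Z^{\frac2{15}}$, or let $\rho$ tend to $0$ if $Z=0$.
\end{proof}

If $u$ is itself in $\cV_M$, we can take $a=u$ and the integral disappears. After scaling and translation, this gives the following corollary.

\begin{col}\label{twoflows}
For all $v$ and $v'$ in $\cV_M$, whatever their directions, and for all $(t,x)$,
\[
\sqrt t\,|(v-v')(t,x)|\leq K\,|v_0-v_0'|_{t,x}^{\frac23}.
\]
\end{col}

\section{The global wellposedness of (NS3D) by induction on scales}

Set $\delta\eqdefa e^{-AM^2}$, where $A$ is a large universal constant. The constants $K$ below do not depend on $A$. We may therefore choose $A$ so that $K\delta^{\frac15}\leq1$ for each of them.

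In the next two lemmas, $u_0$ is regular and $\delta^{90}$-planar, with $\|u_0\|_\cM\leq M$, and $u$ is the maximal solution. We say that $v\in\cV_M$ is \emph{adapted} to $(t,x)$ if
\[
|u_0-v_0|_{t,x}\leq\delta^{14}.
\]
By Lemma \ref{approx}, every $(t,x)$ has an adapted flow. The induction bears on the following property.

\medskip
\noindent$(H_t)$\quad We have $t<T^\star$ and, for every $x$, there is a flow $v$ adapted to $(t,x)$ such that $\sqrt t\,|(u-v)(t,x)|\leq\delta$.
\medskip

This property is compatible with scaling and translations. By Lemma \ref{planar}, it implies
\begin{equation}\label{typeI}
\sqrt t\,\|u(t)\|_{L^\infty}\leq(C_0+1)M.
\end{equation}
The flow in $(H_t)$ depends on the point. Let us first show that one flow can be used in a large region.

\begin{lem}\label{spread}
Let $v$ be adapted to $(1,0)$. If $t\in[\delta^4,1]$ and $(H_t)$ holds, then
\[
\sqrt t\,|(u-v)(t,x)|\leq2\delta\quad\hbox{for }|x|\leq\delta^{-4}.
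\]
\end{lem}

\begin{proof}
Let $v'$ be the flow given by $(H_t)$ at the point $x$. By \eqref{change},
\[
|v_0-v_0'|_{t,x}\leq|u_0-v_0'|_{t,x}+2\w x^2t^{-\frac34}|u_0-v_0|_{1,0}\leq\delta^{14}+4\delta^{-11}\delta^{14}\leq5\delta^3.
\]
Corollary \ref{twoflows} gives $\sqrt t\,|(v-v')(t,x)|\leq K\delta^2\leq\delta$, and the lemma follows.
\end{proof}

\begin{lem}\label{step}
Let $T>0$. If $(H_t)$ holds for all $t\leq(1-\delta^4)T$, then $(H_T)$ holds.
\end{lem}

\begin{proof}
By scaling, we assume that $T=1$. By \eqref{typeI}, we have $\|u(1-\delta^4)\|_{L^\infty}\leq\frac12C_1M$. As $\delta^4\leq c(C_1M)^{-2}$, \eqref{local} shows that $T^\star>1$ and that
\[
\sqrt t\,\|u(t)\|_{L^\infty}\leq C_1M\quad\hbox{on }]0,1].
\]
By translation, it suffices to consider the point $x=0$. Let $v$ be adapted to $(1,0)$ and set $w=u-v$. Lemma \ref{planar}, and Lemma \ref{energy} with $R=1$, give
\begin{equation}\label{crude}
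\sqrt t\,\|w(t)\|_{L^\infty}\leq CM\andf\|w(t)\|_{L^2_-}\leq K\quad\hbox{on }]0,1].
\end{equation}
Let us estimate $J(t)\eqdefa\|\w x^{-2}|w(t)|^2\|_{L^2}$. For $t$ in $[\delta^4,1-\delta^4]$, we use Lemma \ref{spread} on the ball $|x|\leq\delta^{-4}$ and the first bound of \eqref{crude} outside. The function $\w x^{-2}$ is in $L^2(\R^3)$, and its norm outside this ball is at most $C\delta^2$. Hence
\[
J(t)\leq CM^2\delta^2\,t^{-1}.
\]
For the other values of $t$, \eqref{crude} gives $J(t)\leq\|w\|_{L^\infty}\|w\|_{L^2_-}\leq Kt^{-\frac12}$. We deduce that
\[
|u_0-v_0|_{1,0}+\int_0^1J(t)\,dt\leq\delta^{14}+CM^2\delta^2\log\frac1\delta+K\delta^2\leq K\delta^{\frac95}.
\]
Lemma \ref{compare} with $a=v$ yields $|w(1,0)|\leq K\delta^{\frac65}\leq\delta$.
\end{proof}

We are now in a position to prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
We take $C\geq90A$, so that $u_0$ is $\delta^{90}$-planar.

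\smallskip
\emph{Regular data.} By \eqref{morrey}, we have for all $L\geq1$
\[
|u_0|_{t,x}\leq CL^{\frac12}\sqrt t\,\|u_0\|_{L^\infty}+CML^{-\frac12}.
\]
So, for $t$ small enough, the flow $v=0$ is adapted to $(t,x)$ for every $x$. By \eqref{local}, we also have $\sqrt t\,\|u(t)\|_{L^\infty}\leq\delta$ for small $t$. Thus $(H_t)$ holds on some interval $]0,t_0]$. By Lemma \ref{step} and induction, it holds on $]0,(1-\delta^4)^{-k}t_0]$ for every $k$. Hence $T^\star=\infty$, and \eqref{typeI} is valid for all $t$.

To bound $\|u(t)\|_\cM$, it suffices by invariance to prove that $\int_{B(0,r)}|u(1)|^2\leq CM^2r$ for all $r$. For $r\geq M$, this is Lemma \ref{energy} with $R=r$. For $r\leq M$, let $v$ be adapted to $(1,0)$. As $M\leq\delta^{-4}$, Lemmas \ref{planar} and \ref{spread} give
\[
\int_{B(0,r)}|u(1)|^2\leq4M^2r+C\delta^2r^3\leq CM^2r.
\]
This proves \eqref{bound} for regular data.

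\smallskip
\emph{General data.} The field $u_0^n=e^{\Delta/n}u_0$ is regular and $\|u_0^n\|_\cM\leq M$. It is also $\delta^{90}$-planar, as is seen by applying Definition \ref{defplanar} to $u_0$ with the radius $(r^2+1/n)^{\frac12}$ in place of $r$. The corresponding solutions $u^n$ are thus global and satisfy \eqref{bound}. By \eqref{smooth}, a subsequence converges with all its derivatives, locally uniformly in $]0,\infty[\times\R^3$. The limit $u$ is smooth and satisfies \eqref{bound}. By \eqref{bilin}, the integrand in \eqref{duhamel} is bounded by $CM^2(t-s)^{-\frac34}s^{-\frac34}$, uniformly in $n$. So $u$ satisfies \eqref{duhamel}, by dominated convergence.

\smallskip
\emph{Uniqueness.} Set $N_T(f)=\sup_{t\leq T}\sqrt t\,\|f(t)\|_{L^\infty}$, and assume that $N_T(e^{t\Delta}u_0)$ tends to $0$ with $T$. By \eqref{bilin},
\[
N_T(u^n)\leq N_T(e^{t\Delta}u_0)+CM^{\frac12}N_T(u^n)^{\frac32}.
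\]
The left-hand side is continuous in $T$ and vanishes at $T=0$. Hence $N_T(u^n)\leq2N_T(e^{t\Delta}u_0)$ for small $T$, uniformly in $n$, and $N_T(u)$ tends to $0$ with $T$. Let $\tilde u$ be another solution with this property, bounded by $\tilde M$ in $\cM$ near $t=0$. Then \eqref{bilin} gives
\[
N_T(u-\tilde u)\leq C\bigl(MN_T(u)+\tilde MN_T(\tilde u)\bigr)^{\frac12}N_T(u-\tilde u).
\]
Thus $u=\tilde u$ for small times, and then for all times by the uniqueness of bounded solutions.

Finally, let $u_0$ be in $\dot H^{\frac12}$. The maximal Fujita-Kato solution $\tilde u$ is continuous with values in $L^3$, and $N_T(\tilde u)$ tends to $0$ with $T$ (see \cite{FK,Ka}). It therefore coincides with $u$. It is bounded away from $t=0$ by \eqref{bound}, so it is global by Serrin's criterion. By \cite{GIP}, every global Fujita-Kato solution belongs to $C_b(\R^+;\dot H^{\frac12})\cap L^2(\R^+;\dot H^{\frac32})$.
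\end{proof}

\section{Slowly varying initial data and thin tubes}

\begin{proof}[Proof of Theorem \ref{thmslow}]
Write $[f]_\e(x)=f(x_\h,\e x_3)$. We have $\|[f]_\e\|_\cM\leq\sqrt2\|f\|_{\LVLH}$. In particular, $\|u_{0,\e}\|_\cM\leq C\|(v_0^\h,w_0)\|_{\LVLH}$ for $\e\leq1$. By \eqref{morrey} and \eqref{embed},
\[
\|\p_3[f]_\e\|_{\dot B^{-2}_{\infty,\infty}}\leq C\min\bigl(\|f\|_{\LVLH},\ \e^{\frac12}\|\p_zf\|_{L^2_\vv(\dot H^{-\frac12}_\h)}\bigr).
\]
The second bound shows that \eqref{explicit} implies \eqref{uni}. It also shows that the left-hand side tends to $0$ with $\e$ when $f$ is in $C_c^\infty(\R^3)$. By the first bound and density, the same is true for every $f$ in $C_0(\R_\vv;L^2_\h)$. Thus \eqref{uni} holds for small $\e$.

By the same density, $u_{0,\e}$ is a limit in $\cM$ of bounded functions. Hence, by \eqref{morrey}, $\sqrt t\,\|e^{t\Delta}u_{0,\e}\|_{L^\infty}$ tends to $0$ with $t$, and the uniqueness statement applies.
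\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtube}]
In this proof, the constants may depend on the framed curve and on $\Psi$. The fields $\Psi_\e$ and $F=\curl\Psi_\e$ are supported in a tube of radius $C\e$, whose intersection with any ball of radius $r$ has volume at most $C\e^2r$. In the coordinates $(s,y)$, we have $F=\e^{-1}G(s,y/\e,\e)$ with $G$ smooth, and
\[
n_3\cdot\nabla=(1+O(|y|))\p_s+O(|y|)\nabla_y .
\]
It follows that
\[
\|\Psi_\e\|_\cM\leq C\e,\quad\|F\|_\cM\leq C,\quad|\nabla F|\leq C\e^{-2}\andf|n_3\cdot\nabla F|\leq C\e^{-1}.
\]
We claim that, for all $x$ and $r$, there is a unit vector $e$ such that
\begin{equation}\label{claim}
r^2|e\cdot\nabla e^{r^2\Delta}F|\leq C\e^{\frac15}\quad\hbox{on }B(x,r\e^{-\frac15}).
\end{equation}
If $r\geq\e^{\frac45}$, any $e$ will do, since \eqref{morrey} applied to $\Psi_\e$ bounds the left-hand side by $C\e/r$. If $r\leq\e^{\frac45}$, the ball $\mathcal B=B(x,2r\e^{-\frac15})$ has radius at most $2\e^{\frac35}$. Let $e$ be the value of $n_3$ at a point of $\mathcal B$ which lies in the tube, or any unit vector if there is no such point. Then $|e-n_3|\leq C\e^{\frac35}$ on the part of the tube contained in $\mathcal B$. Thus $|e\cdot\nabla F|\leq C\e^{-\frac75}$ on $\mathcal B$. The contribution of $\mathcal B$ to the left-hand side of \eqref{claim} is at most $Cr^2\e^{-\frac75}\leq C\e^{\frac15}$. That of its complement is at most $Cr^2\e^{-2}\exp(-c\e^{-\frac25})$. This proves \eqref{claim}.

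For small $\e$ and $\lambda\leq|\log\e|^{\frac12}$, the field $\lambda F$ is therefore $\e^{\frac16}$-planar. Theorem \ref{main} applies with $M=\max(1,C\lambda)$, provided that $\lambda\leq c|\log\e|^{\frac12}$.

For the last assertion, let $e$ be a unit vector, and choose $s$ at which $e\cdot\gamma(s)$ is maximal. Then $e$ is orthogonal to $n_3(s)$. Read in the frame at $s$, the fields $\e F(\gamma(s)+\e\,\cdot)$ are bounded and converge locally uniformly to $\curl\Psi$, uniformly in $s$. Since $\curl\Psi$ is nonzero and compactly supported in $\R^2$, we have $\|e'\cdot\nabla e^{\Delta}\curl\Psi\|_{L^\infty}\geq2c>0$ for all unit vectors $e'$ of $\R^2$. Hence $\e^2\|e\cdot\nabla e^{\e^2\Delta}F\|_{L^\infty}\geq c$ for small $\e$.
\end{proof}

\section{A polynomial bound for (NS2.5D)}

As in \cite{CZ}, we use Wiegner's method \cite{Wi}. The new point is to take a splitting radius proportional to $(1+t)^{-\frac12}$ with a small constant. Set $E(t)=\|u^\h(t)\|_{\LVLH}$ and $\omega=\p_1u^2-\p_2u^1$, so that $\|\nabla_\h u^\h\|_{L^2_\h}=\|\omega\|_{L^2_\h}$. We recall two facts from \cite{CZ}. First, by Section 2 of that paper, the solution is global and
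\begin{equation}\label{sub}
(\p_t-\e^2\p_z^2)\|u^\h\|^2_{L^2_\h}\leq-2\|\omega\|^2_{L^2_\h}\andf(\p_t-\e^2\p_z^2)\|\omega\|^2_{L^2_\h}\leq0.
\end{equation}
Second, by its Corollary 3.1, for any positive function $g$ and with $G(t)=\exp(2\int_0^tg^2)$,
\begin{equation}\label{wiegner}
E^2(t)G(t)\leq m^2+C\int_0^t\Bigl(\|e^{s\Delta_\h}u_0^\h\|^2_{\LVLH}+g^4(s)\Bigl(\int_0^sE^2\Bigr)^2\Bigr)g^2(s)G(s)\,ds .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm25}]
By scaling, we assume that $T=1$. By \eqref{sub} and the maximum principle, $E(t)\leq m$ and $\|\omega(t)\|^2_{\LVLH}\leq Qm^2$. For fixed $s$, the function $(t-s)\|\omega\|^2_{L^2_\h}+\frac12\|u^\h\|^2_{L^2_\h}$ is also a subsolution for $t\geq s$. Applying the maximum principle between the times $t/2$ and $t$, we get
\begin{equation}\label{vort}
\|\omega(t)\|^2_{\LVLH}\leq\min\bigl(Qm^2,\ t^{-1}E^2(t/2)\bigr).
\end{equation}
Let $0<\alpha\leq\sigma$ and $g^2(t)=\alpha/(1+t)$, so that $G(t)=(1+t)^{2\alpha}$. Define
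\[
H(t)\eqdefa\sup_{s\leq t}(1+s)^\alpha E^2(s).
\]
For $s\leq t$, we have
\[
\|e^{s\Delta_\h}u_0^\h\|^2_{\LVLH}\leq2m^2(1+s)^{-\alpha}\andf\int_0^sE^2\leq2mH(t)^{\frac12}(1+s)^{1-\frac\alpha2}.
\]
Inserting these bounds in \eqref{wiegner} gives $H(t)\leq Cm^2+C\alpha^2m^2H(t)$. We choose $\alpha=\min(\sigma,c/m)$ with $c$ small, and obtain $E^2(t)\leq Cm^2(1+t)^{-\alpha}$. By \eqref{vort}, the contribution of $[0,1]$ to \eqref{diss} is at most $m^2(1+\log_+Q)$, and that of $[1,\infty[$ is at most $Cm^2/\alpha$. The theorem follows.
\end{proof}

\end{document}
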